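\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,theorem}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Tr}{\mathop{\mathrm{Tr}}}
\newcommand{\dist}{\mathop{\mathrm{dist}}}
\newcommand{\supp}{\mathop{\mathrm{supp}}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{kor}[thm]{Corollary}
\theorembodyfont{\normalfont}
\newtheorem{bem}[thm]{Remark}
\newtheorem{bsp}[thm]{Example}
\newcommand{\qed}{\hspace*{\fill}{\bfseries q.e.d.}\par\medskip}
\newenvironment{pro}{\par\noindent{\bfseries Proof:} }{\qed}

\begin{document}

\title{Extreme eigenvalues at the band edges\\
of randomly perturbed periodic lattice operators}
\author{Claude}
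\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the limit law of the first eigenvalues next to a spectral edge of
$H_\omega=H_0+V_\omega$ in a large cube. Here $H_0$ is a periodic lattice operator
and $V_\omega$ a bounded i.i.d.\ potential. After unfolding with the integrated
density of states these eigenvalues converge to a Poisson process, and their
localization centres become independent and uniform. For H\"older continuous single
site laws this holds in every dimension, at outer and at internal band edges, with no
condition on the Hessian of the Floquet eigenvalues. At the bottom of the spectrum of
the Anderson model it holds for every non-degenerate bounded law.
\end{abstract}

\section{Introduction and results}\label{sec1}

\subsection*{Extreme eigenvalues}

Close to an edge of its spectrum a random Schr\"odinger operator has very few states.
Each is created by a large region in which the potential is untypically low, and
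different regions are nearly independent. One therefore expects the first eigenvalues
of a large sample to form a Poisson process.

Minami \cite{Mi} proved Poisson statistics at fixed energies in the localized regime
where the density of states is positive. This does not reach the first eigenvalues,
which lie in the Lifshitz tail. Their law is known for several classes of unbounded
potentials \cite{GMS,As,BiK}. For bounded potentials Germinet and Klopp \cite{GK}
obtained it in dimension one, and in higher dimensions for models with a modified
kinetic term. To our knowledge the problem has remained open for the Anderson model in
dimension $d\ge2$, even with the uniform distribution. Theorem~\ref{main} solves it and
covers internal band edges as well.

Our starting point is an idea of Veseli\'c \cite{Ve}, which builds on Klopp \cite{Kl}.
He compares the integrated density of states (IDS) with that of periodic
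approximations, which have no spectrum in the gap. \v{C}eby\v{s}ev's inequality then
turns smallness of the IDS into an upper bound for the probability of an eigenvalue
near the edge. We make the comparison two-sided, with an error far below the Lifshitz
tail itself. Then we show that on a suitable scale \v{C}eby\v{s}ev's inequality is
asymptotically an equality. This second step is the main new ingredient.

The model and the statements follow below. Section~\ref{sec2} derives the Poisson limit
from Proposition~\ref{tech} and compares it with earlier work. Section~\ref{sec3}
provides two tools, Section~\ref{sec4} proves the approximation theorem for the IDS,
and Section~\ref{sec5} excludes pairs of states. The appendix treats singular laws and
the localization centres.

\subsection*{The model}

Let $d,m\ge1$. We call the points of $\ZZ^d$ \emph{cells} and those of
$\ZZ^d\times\{1,\dots,m\}$ \emph{sites}. A set of cells is identified with the set of
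its sites, and $|x-y|$ is the distance of the cells in the maximum norm. Let $H_0$ be a
self-adjoint, translation invariant operator on $\ell^2(\ZZ^d\times\{1,\dots,m\})$ with
$H_0(x,y)=0$ for $|x-y|>1$. Every periodic operator of finite range on $\ell^2(\ZZ^d)$
takes this form once its sites are grouped into cells. Put
\[
H_\omega:=H_0+V_\omega,\qquad (V_\omega\psi)(x):=\omega_x\psi(x).
\]
The $\omega_x$ are i.i.d.\ with law $\mu$, where
$0=\min\supp\mu<\omega_{\max}:=\max\supp\mu<\infty$.

We assume that $0$ is a lower band edge at a gap which the potential cannot close, and
that it is not a flat band. Precisely, for some $b\in\,]0,\omega_{\max}]$,
\begin{equation}\label{edge}
0\in\sigma(H_0),\qquad [-\omega_{\max}-3b,0[\ \subset\rho(H_0),\qquad \ker H_0=\{0\}.
\end{equation}
The case $0=\inf\sigma(H_0)$ is included. In addition we assume one of the following.
\begin{itemize}
\item[(A)] There are $C,\alpha>0$ with $\mu(J)\le C|J|^\alpha$ for all intervals $J$.
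\item[(B)] $H_0=-\Delta+V_0$ on $\ell^2(\ZZ^d)$ with periodic $V_0$, and
$0=\inf\sigma(H_0)$. No regularity of $\mu$ is required.
\end{itemize}

Let $N$ be the IDS per cell, that is, the distribution function of the sum of the
averaged spectral measures at the $m$ sites of one cell. In case (A) it is H\"older
continuous, by the spectral averaging bound \cite{CHK,CGK}
\[
\EE\langle\delta_x,\chi_J(H_\omega)\delta_x\rangle\le 8\sup_u\mu([u,u+|J|]).
\]
In case (B) it is continuous, because the density of states of $-\Delta$ plus a bounded
potential on $\ZZ^d$ has no atoms \cite{DS,BKl}. The same fact shows that such periodic
operators have no eigenvalues. We set $\cN(E):=N(E)-N(0)$.

The \emph{periodic approximation} $H_{\omega,L}$ is the operator on the torus
$\Lambda_L:=(\ZZ/L\ZZ)^d$, $L\ge3$, that is, on a cube with periodic boundary
conditions. Floquet theory gives $\sigma(H_{0,L})\subset\sigma(H_0)$. Hence neither
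$H_\omega$ nor $H_{\omega,L}$ has spectrum in $[-3b,0[$, and the number of negative
eigenvalues of $H_{\omega,L}$ equals that of $H_{0,L}$. Let
$\lambda_1\le\lambda_2\le\dots$ be the non-negative eigenvalues of $H_{\omega,L}$ and put
\[
X_L(E):=\#\{j:\lambda_j\le E\},\qquad \xi_j:=L^d\cN(\lambda_j).
\]
Choose orthonormal eigenfunctions $\psi_j$, and let $x_j\in\{0,\dots,L-1\}^d$ be a cell
in which $|\psi_j|$ attains its maximum. Any measurable choice will do.

\subsection*{Results}

\begin{thm}\label{main}
Assume (\ref{edge}) and either (A) or (B). Then the following holds as $L\to\infty$.
\begin{itemize}
\item[(i)] The point process $\sum_j\delta_{\xi_j}$ converges in law to the Poisson
process of intensity one on $[0,\infty[$.
\item[(ii)] For each $k$ the vector $(x_1/L,\dots,x_k/L)$ is asymptotically uniform on
$[0,1]^{dk}$ and asymptotically independent of $(\xi_1,\dots,\xi_k)$.
\end{itemize}
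\end{thm}

Part (i) rests on the next proposition. For $t>0$ and large $L$ put
\[
E_t=E_t(L):=\max\{E:\ \cN(E)\le tL^{-d}\}.
\]
Then $\cN(E_t)=tL^{-d}$ and $\#\{j:\xi_j\le t\}=X_L(E_t)$.

\begin{prp}\label{tech}
For large $L$ there are i.i.d.\ random non-decreasing functions $Y_1,\dots,Y_K$ of the
energy, with values in $\{0,1,2,\dots\}$ and with $K=K(L)\to\infty$, such that for every
$t>0$
\begin{itemize}
\item[(a)] $\sum_{j}Y_j(E_t)\le X_L(E_t)$ for large $L$,
\item[(b)] $K\,\EE Y_1(E_t)\to t$ and $\EE X_L(E_t)\to t$,
\item[(c)] $K\,\EE(Y_1(E_t)-1)_+\to0$.
\end{itemize}
\end{prp}

\begin{bem}
Upper edges are treated by passing to $-H_\omega$. In case (B) one also conjugates with
the parity sign $\pm1$ of the lattice points, using cells of even side. If
$\supp\mu=[0,\omega_{\max}]$, the almost sure spectrum is
$\sigma(H_0)+[0,\omega_{\max}]$. So for $H_0=-\Delta+V_0$ and, say, the uniform law, the
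theorem applies at \emph{every} spectral edge.

We do not treat operators on $L^2(\RR^d)$, nor laws with atoms at internal edges. We
also do not decide whether the unfolding can be replaced by an affine rescaling, which
is a question about the local behaviour of $N$.
\end{bem}

\begin{bsp}
On $\ZZ^2$ let $H_0$ be the adjacency operator plus the potential
$v(-1)^{x_1+x_2}-v$, where $2v>\omega_{\max}$. The band functions are
$-v\pm(v^2+4(\cos\theta_1+\cos\theta_2)^2)^{1/2}$. The edge $0$ is attained on curves
(cf.\ \cite{FK}), so the Floquet eigenvalues are not regular in the sense of \cite{Ve}.
Theorem~\ref{main} applies to every law satisfying (A).
\end{bsp}

The case of the first eigenvalue gives an asymptotic formula for the probability which,
in the continuum, is bounded in \cite{Ve}.

\begin{kor}\label{cor}
Under the assumptions of Theorem~\ref{main},
\[
\lim_{L\to\infty}\ \sup_{E\ge0}\
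\Bigl|\PP\{\sigma(H_{\omega,L})\cap[0,E]=\emptyset\}-e^{-L^d\cN(E)}\Bigr|=0 .
\]
\end{kor}

\section{Poisson limits and related work}\label{sec2}

We first deduce part (i) of Theorem~\ref{main} from Proposition~\ref{tech}. Fix
$0=t_0<t_1<\dots<t_r$ and let $i\ge1$. By (a) and (b), the difference
$X_L(E_{t_i})-\sum_jY_j(E_{t_i})$ is a non-negative integer whose expectation tends to
zero. So it vanishes with probability tending to one. By (c) we may also replace
$Y_j(E_{t_i})$ by the indicator of $\{Y_j(E_{t_i})\ge1\}$, and
\[
K\,\PP\{Y_1(E_{t_i})\ge1\}\to t_i .
\]
These events increase with $i$ and are independent for different $j$. Count the indices
$j$ for which the event occurs for the first time at $i$. The counts are multinomial and
converge to independent Poisson variables with means $t_i-t_{i-1}$. This proves (i).

The event in Corollary~\ref{cor} lies between $\{\xi_1>L^d\cN(E)\}$ and
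$\{\xi_1\ge L^d\cN(E)\}$. The distribution function of $\xi_1$ converges uniformly,
since its limit is continuous. This proves the corollary.

The reduction to independent cubes is the scheme of \cite{Mi,GK}. The difficulty is (c).
For the number $X$ of eigenvalues of a cube $D$ in an interval $J$, Minami's estimate
bounds $\EE X(X-1)$ by $C(|J||D|)^2$. Germinet and Klopp replace one factor $|J|$ by the
density of states measure of $J$. They thus need $|J||D|$ to be small. At the bottom of
the spectrum $J=[0,E]$, and $D$ must contain a well of diameter about $E^{-1/2}$. Hence
$|J||D|$ is at least of order $E^{1-d/2}$, which is not small for $d\ge2$.

We gain the small factor from entropy instead. If a cube has two eigenvalues near the
edge, one of them survives any change of the potential at a single site. The well
consists almost entirely of low sites. So there are many ways to raise one site in it,
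and few ways to undo such a change. The point is to say where the well is, in a manner
which is stable under the change and does not depend on the shape of the band. A Gibbs
state does this.

Several ingredients are borrowed. Resampling one site, combined with rank one
interlacing, is the method of Combes, Germinet and Klein \cite{CGK}. Comparing
probabilities through many local modifications is classical, see Kesten \cite{Ke}. The
trace exponential comes from matrix Chernoff bounds \cite{AW,Tr}. Sperner's lemma
entered localization theory with Bourgain and Kenig \cite{BoK}, see also \cite{AGKW}.

The closest result for large wells in $d\ge2$ that we know is Sznitman's \cite{Sz}. He
bounds the lowest spectral gap among Poissonian obstacles from below, on the expected
scale. Localization near the edge for Bernoulli potentials in general dimension is the
subject of \cite{LLZ}. Our proof uses no localization theorem and no multi scale
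analysis.

\section{The Birman--Schwinger matrix and a Gibbs state}\label{sec3}

From now on $L$ is large, and $c,C$ are positive constants which depend only on $H_0$,
$\mu$ and $b$. We fix the scales
\[
T:=\lceil\log L\rceil,\quad \epsilon:=T^{-1/(2d)},\quad \delta:=e^{-T^9},\quad
s:=T^{10},\quad \ell:=T^{21},\quad L_1:=\lceil\delta^{-2}\rceil .
\]
With $A:=21d+2$ let $a:=\min\{u:\mu([0,u])\ge T^{-A}\}$. Then $a\to0$ and
\begin{equation}\label{quant}
\mu([0,a[)\le T^{-A}\le\mu([0,a]).
\end{equation}
This quantile makes assumptions on the thickness of $\mu$ near $0$ unnecessary. All
energies below are taken in $I:=[-\epsilon,a+\epsilon]$. The letter $\Lambda$ denotes a
torus of side $L'\in\{L,L_1\}$.

Put $w:=\omega_{\max}+b$. By (\ref{edge}) the operator $G_E:=(H_0+w-E)^{-1}$ is bounded
uniformly in $|E|\le b$. Its symbol is analytic in a fixed strip, so the kernels of
$G_E$ and $\partial_EG_E=G_E^2$ are bounded by $Ce^{-c|x-y|}$. The kernels on $\Lambda$
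are obtained by periodization and obey the same bound. On $\ZZ^d$ and on $\Lambda$ define
\[
\bar M_E:=(w-V_\omega)^{-1}-G_E .
\]
On $\ZZ^d$ let $M_E$ be $\bar M_E$ with the matrix elements for $|x-y|>s$ deleted. On
$\Lambda$ we use the same truncated kernel, wrapped around the torus. In both cases
\begin{equation}\label{trunc}
\|M_E-\bar M_E\|\le Ce^{-cs},\qquad -C\le\partial_EM_E\le-c .
\end{equation}
For a finite set $D$ of cells let $M_E^D$ be the restriction of $M_E$ to $D$. Write
$\nu(\cdot)$ for the number of non-positive eigenvalues and put
\[
Y^D(E):=\nu(M_E^D).
\]
If $D$ lies in a cube of side $2\ell$, it does not matter whether we regard it as a
subset of $\ZZ^d$ or of $\Lambda$.

\begin{lem}\label{BS}
The number $Y^D(E)$ is non-decreasing in $D$ and in $E$. It is additive over sets at
mutual distance greater than $s$. It depends only on the $\omega_x$ in $D$, and changes
by at most one if one of them is changed. Moreover
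\begin{equation}\label{XY}
Y^\Lambda(E-\delta)\le X_{L'}(E)\le Y^\Lambda(E+\delta).
\end{equation}
\end{lem}

\begin{pro}
The first statements follow from (\ref{trunc}) and the min-max principle. Put
$F:=H_{0,L'}+w-E$ and $W:=w-V_\omega>0$. Taking the two Schur complements shows that
\[
\begin{pmatrix}F&1\\1&W^{-1}\end{pmatrix}
\]
is congruent both to $(H_{\omega,L'}-E)\oplus W^{-1}$ and to $F\oplus\bar M_E$. By
(\ref{edge}), $\nu(F)$ is the number of negative eigenvalues of $H_{0,L'}$. Therefore
$X_{L'}(E)=\nu(\bar M_E)$. Since $e^{-cs}$ is much smaller than $\delta$, (\ref{trunc})
gives $M_{E+\delta}\le\bar M_E\le M_{E-\delta}$, and (\ref{XY}) follows.
\end{pro}

Next we locate the well. Call a site \emph{low} if $\omega_x\le\omega_{\max}/2$ and
\emph{high} otherwise. A site is low with probability $p\in\,]0,1[$. Let
$P:=\chi_{[0,\sqrt\epsilon]}(H_0)$ on the infinite lattice.

The determinant of the Floquet matrix $h(\theta)$ of $H_0$ is a trigonometric polynomial.
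It does not vanish identically, because $\ker H_0=\{0\}$. If $h(\theta)$ has an
eigenvalue in $[0,\sqrt\epsilon]$, then $|\det h(\theta)|\le C\sqrt\epsilon$. The
sublevel sets $\{|f|\le u\}$ of a non-zero trigonometric polynomial have measure at most
a constant times a positive power of $u$ (Remez inequality). Hence there is $\tau>0$ with
\begin{equation}\label{beta}
\|P\delta_x\|^2\le1/\beta\quad\text{for all }x,\qquad \beta:=c\,\epsilon^{-\tau}.
\end{equation}
For a cube $D$ with $n$ sites we define on $\ell^2(D)$
\[
P_D:=\one_DP\one_D,\qquad v_x:=P_D\delta_x,\qquad
S_D:=\sum_{x\in D\ \mathrm{low}}v_xv_x^* .
\]
Note that $\sum_{x\in D}v_xv_x^*=P_D^2\le1$ and $\|v_x\|^2\le1/\beta$.

\begin{lem}\label{well}
Suppose that $\omega_x\ge a$ on $D$ and that $M_E^D$ has an eigenvalue $\le\epsilon$.
Then $\|S_D\|\ge1-C\epsilon^{1/4}$.
\end{lem}

\begin{pro}
Let $v$ be a normalized eigenvector, extended by zero to $\ZZ^d$. Since
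$E\le a+\epsilon$, (\ref{trunc}) gives $\langle v,\bar M_av\rangle\le C\epsilon$. Write
\[
\bar M_a=\bigl[(w-V_\omega)^{-1}-(w-a)^{-1}\bigr]
+\bigl[(w-a)^{-1}-(H_0+w-a)^{-1}\bigr].
\]
On $D$ the first bracket is at least $c\one_{\rm high}$. The second is at least
$c\sqrt\epsilon\,(1-P)$; note that $(H_0+w-a)^{-1}$ is negative on the bands below the
gap. So $\|\one_{\rm high}v\|$ and $\|(1-P)v\|$ are at most $C\epsilon^{1/4}$. It follows
that $\langle v,S_Dv\rangle=\|\one_{\rm low}P_Dv\|^2\ge1-C\epsilon^{1/4}$.
\end{pro}

\begin{lem}\label{gibbs}
(a) For $0\le t\le\beta$ the quantity $\langle v_x,e^{tS_D}v_x\rangle$ is multiplied by
at most $e$ when $x$ is changed from high to low.

(b) There is $p_2<1$, depending only on $p$, with
$\PP\{\|S_D\|\ge p_2\}\le ne^{-c\beta}$.
\end{lem}

\begin{pro}
(a) Let $S'$ be $S_D$ without the term of $x$. Put $S=S'+uv_xv_x^*$ and
$f(u)=\langle v_x,e^{tS}v_x\rangle$. Duhamel's formula, and H\"older's inequality for the
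spectral measure of $v_x$, give
\[
f'(u)=t\int_0^1\langle v_x,e^{rtS}v_x\rangle\,\langle v_x,e^{(1-r)tS}v_x\rangle\,dr
\le t\|v_x\|^2f(u)\le f(u).
\]
Hence $f(1)\le ef(0)$.

(b) Put $\Phi(t)=\EE\Tr e^{tS_D}$ and $p_1=ep/(ep+1-p)<1$. Averaging over the site $x$
and using (a), we get for $t\le\beta$
\[
\Phi'(t)=\sum_x\EE\bigl[\one_{x\ \rm low}\langle v_x,e^{tS_D}v_x\rangle\bigr]
\le p_1\sum_x\EE\langle v_x,e^{tS_D}v_x\rangle\le p_1\Phi(t).
\]
So $\Phi(\beta)\le ne^{p_1\beta}$. Apply \v{C}eby\v{s}ev's inequality with
$p_2=(1+p_1)/2$.
\end{pro}

\section{IDS approximation theorem}\label{sec4}

Let $y(E):=\EE Y^D(E)$, where $D$ is a cube of side $\ell$. The following theorem
compares $y$ with the IDS. The error $\delta$ is smaller than every power of $1/L$.

\begin{thm}\label{approx}
If $E-3\delta$ and $E+3\delta$ lie in $I$, then
\[
(1-C/T)\,\ell^{-d}y(E-2\delta)-C\delta\ \le\ \cN(E)\ \le\
(1+C/T)\,\ell^{-d}y(E+3\delta)+C\delta .
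\]
\end{thm}

The proof takes three lemmata. The first is the lattice form of the comparison in
\cite{Kl,Ve}. On the lattice, polynomials can replace the Helffer--Sj\"ostrand formula.

\begin{lem}\label{per}
$\cN(E-\delta)-C\delta\le L_1^{-d}\,\EE X_{L_1}(E)\le\cN(E+\delta)+C\delta$.
\end{lem}

\begin{pro}
A closed path of at most $L_1-2$ steps on $\Lambda_{L_1}$ lifts to a closed path in
$\ZZ^d$, and distinct sites of the lift are distinct on the torus. So for polynomials $q$
of degree at most $L_1-2$,
\[
L_1^{-d}\,\EE\Tr q(H_{\omega,L_1})=\int q\,dN .
\]
Let $g$ have Lipschitz constant $1/\delta$. By Jackson's theorem, on a fixed interval
containing all spectra, $g$ is within $C/(\delta L_1)\le C\delta$ of such a polynomial.
Hence the identity holds for $g$ up to an error $C\delta$. Choose $g$ piecewise linear,
equal to $1$ on $[-2b,E]$ and to $0$ outside $[-3b,E+\delta]$. As there is no spectrum in
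$[-3b,0[$, this gives the upper bound. Replacing $E$ by $E-\delta$ in the definition of
$g$ gives the lower bound.
\end{pro}

Let $\ell_0:=\lceil C_0/\epsilon\rceil$, with a large constant $C_0$ fixed below. A cube
$Q$ of side $\ell_0$ is \emph{bad} if $\omega_x<a$ for some $x\in Q$, or if
$\|S_Q\|\ge p_2$. A bad cube stays bad when the potential is lowered. If $Q$ is not bad,
then $M_E^Q\ge\epsilon$ by Lemma~\ref{well}.

By (\ref{quant}) and Lemma~\ref{gibbs}, a cube is bad with probability at most
$m\ell_0^d(T^{-A}+e^{-c\beta})\le T^{1-A}$. Disjoint cubes are independent and
$(2\ell)^dT^{1-A}\le1/e$. Therefore, for every $k$,
\begin{equation}\label{crowd}
\PP\{\text{a given cube of side $2\ell$ contains $k$ disjoint bad cubes}\}\le e^{-k}.
\end{equation}
Let $\cB$ be the union of all bad cubes in $\Lambda$.

\begin{lem}\label{decay}
Let $v$ be a normalized eigenvector with eigenvalue $\kappa\le0$, either of $M_E^D$ for
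some $D\subset\Lambda$, or of $\bar M_E$ on $\Lambda$. Then $\cB\ne\emptyset$ and
\[
\bigl\|e^{c_1\epsilon\dist(\cdot,\cB)}v\bigr\|^2\le C/\epsilon
\]
with a constant $c_1>0$.
\end{lem}

\begin{pro}
Let $\Theta$ be a constant with $\Theta\ge\|M_E\|+1$, and put
$\tilde M=M_E+\Theta\one_\cB$. Its restriction to any cube $Q$ of side $\ell_0$, bad or
not, is at least $\epsilon$. Hence
\[
\ell_0^{-d}\sum_Q\one_Q\tilde M\one_Q\ge\epsilon .
\]
The kernel of the left side differs from that of $\tilde M$ by at most
$d|x-y|\,|M_E(x,y)|/\ell_0$. By Schur's test the difference has norm at most
$C/\ell_0\le\epsilon/4$, if $C_0$ is large. So for each operator $M$ of the lemma we have
$M+\Theta\one_\cB\ge\epsilon/2$. In particular $\cB\ne\emptyset$.

Now use the Combes--Thomas argument. Put $\phi=c_1\epsilon\dist(\cdot,\cB)$. For small
$c_1$, Schur's test gives $\|e^\phi Me^{-\phi}-M\|\le\epsilon/4$. Therefore
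\[
\frac\epsilon4\,\|e^\phi v\|^2\le
\mathrm{Re}\,\langle e^\phi v,\,e^\phi(M+\Theta\one_\cB-\kappa)v\rangle
=\Theta\|\one_\cB v\|^2\le\Theta .
\]
\end{pro}

Let $U$ be the set of cells within distance $s$ of $\cB$. Split it into \emph{clusters}
$\cC$ by joining cells at distance at most $s$. Then $Y^U=\sum_\cC Y^\cC$. Place
$K':=\lfloor L'/(\ell+s)\rfloor^d$ cubes $D_j$ of side $\ell$ in $\Lambda$, on a regular
grid and at mutual distance greater than $s$. Then $K'\ell^d=(1+O(1/T))L'^d$. Put
\[
Z_j(E):=\sum_{\cC\subset D_j}Y^\cC(E)\le Y^{D_j}(E).
\]

\begin{lem}\label{clus}
(a) $Y^\Lambda(E)\le Y^U(E+\delta)$.

(b) $(1-C/T)\,\EE Y^U(E)\le\sum_j\EE Z_j(E)+\delta\le K'y(E)+\delta$.
\end{lem}

\begin{pro}
(a) The non-positive spectral subspace of $M_E^\Lambda$ has dimension at most $mL_1^d$.
We have $\epsilon s\ge T^{19/2}$ and $\log L_1\le3T^9$. So Lemma~\ref{decay} and the
Cauchy--Schwarz inequality give
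\begin{equation}\label{out}
\|\one_{\Lambda\setminus U}v\|\le\delta^2\|v\|
\end{equation}
for all $v$ in this subspace. Thus $v\mapsto\one_Uv$ is injective there, and
$\langle\one_Uv,M_E\one_Uv\rangle\le C\delta^2\|\one_Uv\|^2$. By (\ref{trunc}) the form
of $M_{E+\delta}^U$ is non-positive on the image.

(b) Suppose a cluster contains a cell $x$ and another cell at distance greater than
$5s^2$ from $x$. For each $k=1,\dots,s$ it then contains a cell whose distance from $x$
lies in $]5ks-s,5ks]$. Within distance $s$ of that cell there is a bad cube. Since
$\ell_0\le s/2$, these $s$ bad cubes are disjoint, and they lie in the cube of side
$2\ell$ around $x$. By (\ref{crowd}) this happens for some $x$ with probability at most
$L_1^de^{-s}$. The contribution of this event to $\EE Y^U$ is at most
$mL_1^{2d}e^{-s}\le\delta$.

Otherwise every cluster fits into a cube of side $11s^2=11\ell/T$. Translate all $D_j$ by
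the same $z\in\Lambda$. A given cluster lies in one of the translated cubes for at least
$K'(\ell-11s^2)^d\ge(1-C/T)L'^d$ values of $z$. By translation invariance
$\sum_j\EE Z_j$ does not depend on $z$. Averaging over $z$ proves (b).
\end{pro}

Lemma~\ref{BS} gives
\begin{equation}\label{lower}
\sum_jY^{D_j}(E-\delta)\le Y^\Lambda(E-\delta)\le X_{L'}(E).
\end{equation}
Together with Lemma~\ref{clus} we obtain
\begin{equation}\label{sand}
K'y(E-\delta)\le\EE X_{L'}(E)\le\EE Y^\Lambda(E+\delta)
\le(1+C/T)K'y(E+2\delta)+2\delta .
\end{equation}
Take $L'=L_1$ and apply Lemma~\ref{per} at the energies $E\pm\delta$. This proves
Theorem~\ref{approx}.
\qed

It remains to check that the energies $E_t$ lie in our window.

\begin{lem}\label{window}
$L^d\cN(a+\epsilon/2)\to\infty$. Hence $0\le E_t\le a+\epsilon/2$ for fixed $t$ and
large $L$.
\end{lem}

\begin{pro}
Since $0\in\sigma(H_0)$, there is a Bloch solution $\varphi$ of $H_0\varphi=0$. For a cube
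$Q$ of side $r=\lceil C/\epsilon\rceil$, the function $u=\dist(\cdot,Q^c)\,\varphi$
satisfies $\|H_0u\|\le\frac\epsilon3\|u\|$ if $C$ is large. If $\omega_x\le a$ on $Q$,
then $\|H_\omega u\|\le(a+\epsilon/3)\|u\|$. By (\ref{quant}) this has probability at
least $T^{-Amr^d}$.

Place $c(L_1/r)^d$ such cubes in $\Lambda_{L_1}$ at mutual distance at least $3$. The
functions $u$ have disjoint supports, and so do their images. There is no spectrum in
$[-3b,0[$, so
\[
L_1^{-d}\,\EE X_{L_1}(a+\epsilon/3)\ge cr^{-d}T^{-Amr^d}\ge e^{-C\sqrt T\log T}.
\]
Lemma~\ref{per} completes the proof.
\end{pro}

\section{Sparsity of pairs of states near the band edge}\label{sec5}

The next lemma takes the place of Minami's estimate. It holds for every law $\mu$ and at
every edge satisfying (\ref{edge}).

\begin{lem}\label{pairs}
If $D$ is a cube of side $\ell$ and $E\in I$, then
\[
\EE\,(Y^D(E)-1)_+\le T^{-c}\,y(E).
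\]
\end{lem}

\begin{pro}
Write $Y=Y^D(E)$ and $n=m\ell^d$. If $\omega$ and $\omega'$ differ at one site, then
\begin{equation}\label{inter}
(Y(\omega)-1)_+\le Y(\omega').
\end{equation}
Let $\Omega_a$ be the event that $\omega_x\ge a$ on $D$. Resampling the site $x$ and using
(\ref{inter}) gives
$\EE[(Y-1)_+\one_{\omega_x<a}]\le\mu([0,a[)\,\EE Y$. We sum over $x$ and use
(\ref{quant}):
\begin{equation}\label{off}
\EE[(Y-1)_+\one_{\Omega_a^c}]\le nT^{-A}\,\EE Y=mT^{-2}\,\EE Y .
\end{equation}

On $\Omega_a$ we use the Gibbs state and the weights
\[
\varrho:=\frac{e^{\beta S_D}}{\Tr e^{\beta S_D}},\qquad
g_x:=\langle v_x,\varrho\,v_x\rangle .
\]
We have $\sum_xg_x\le1$. The entropy of $\varrho$ is at most $\log n$, so
\[
\sum_{x\ \rm low}g_x=\Tr\varrho S_D
\ge\frac{\log\Tr e^{\beta S_D}-\log n}{\beta}\ge\|S_D\|-\frac{\log n}\beta .
\]
Put $\eta:=C\epsilon^{1/4}+\beta^{-1}\log n$. By (\ref{beta}), $\eta\le T^{-c}$.
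Lemma~\ref{well} shows that on $\Omega_a\cap\{Y\ge1\}$
\begin{equation}\label{weights}
\sum_{x\ \rm low}g_x\ge1-\eta,\qquad \sum_{x\ \rm high}g_x\le\eta .
\end{equation}

Fix a site $x$ and all other variables. Let $\omega$ have any low value at $x$, and
$\omega'$ any high value. Then $g_x(\omega)\le e\,g_x(\omega')$, by
Lemma~\ref{gibbs}\,(a) and because $\Tr e^{\beta S_D}$ is larger for $\omega$. Also
$\omega\in\Omega_a$ implies $\omega'\in\Omega_a$. With (\ref{inter}) we conclude that
\[
\EE\bigl[(Y-1)_+\one_{\Omega_a}\,g_x\one_{x\ \rm low}\bigr]
\le\frac{ep}{1-p}\,\EE\bigl[Y\one_{\Omega_a}\,g_x\one_{x\ \rm high}\bigr].
\]
Sum over $x$ and apply (\ref{weights}) on both sides:
\[
(1-\eta)\,\EE[(Y-1)_+\one_{\Omega_a}]\le\frac{ep}{1-p}\,\eta\,\EE Y .
\]
Adding (\ref{off}) proves the lemma.
\end{pro}

We also have to remove the shifts by multiples of $\delta$. This is the main use of the
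hypotheses (A) and (B).

\begin{lem}\label{cont}
For $0\le E\le a+\epsilon/2$ we have
$y(E+3\delta)\le(1+T^{-c})\,y(E-3\delta)+L^{-2d}$.
\end{lem}

\begin{pro}
In case (A), H\"older continuity gives
$\cN(E+5\delta)\le\cN(E-6\delta)+C\delta^\alpha$. Apply the lower bound of
Theorem~\ref{approx} at $E+5\delta$ and the upper bound at $E-6\delta$. Case (B) is proved
in the appendix.
\end{pro}

We can now prove Proposition~\ref{tech}. Take $L'=L$, $K=K'$ and
$Y_j(E):=Y^{D_j}(E-\delta)$. These functions are i.i.d.\ and non-decreasing. By
Lemma~\ref{window} the results above apply near $E_t$. Theorem~\ref{approx} and
$\cN(E_t)=tL^{-d}$ give
\[
\limsup Ky(E_t-3\delta)\le t\le\liminf Ky(E_t+3\delta).
\]
With Lemma~\ref{cont} it follows that
\begin{equation}\label{limit}
Ky(E_t+\vartheta\delta)\to t\qquad\text{for }|\vartheta|\le3 .
\end{equation}
Now (a) is (\ref{lower}). Statement (b) follows from (\ref{limit}) and (\ref{sand}), and
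(c) from (\ref{limit}) and Lemma~\ref{pairs}.
\qed

\section{Appendix}

We begin with a form of Sperner's lemma which is relative to a decreasing event.

\begin{lem}\label{sperner}
Give $\{0,1\}^k$ the uniform measure, where $k\ge cT^8$. If an antichain $\mathcal A$ is
contained in a decreasing set $\mathcal D$, then
\[
\PP(\mathcal A)\le CT^{-3}\,\PP(\mathcal D)+2e^{-2T^2}.
\]
\end{lem}

\begin{pro}
Let $\pi_i$ be the probability of the level with $i$ ones, and let $\alpha_i$ be the
fraction of this level which belongs to $\mathcal A$. A uniformly random maximal chain
meets $\mathcal A$ at most once. If it does so at level $i$, its elements at all levels
$j\le i$ lie in $\mathcal D$. Hence
\[
\PP(\mathcal D)\ge\sum_i\alpha_i\sum_{j\le i}\pi_j .
\]
Suppose $|i-k/2|\le T\sqrt k$ and $i-\sqrt k/T\le j\le i$. Then
$\pi_{j-1}/\pi_j\ge1-CT/\sqrt k$ throughout this range, so $\pi_j\ge c\pi_i$. Thus
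$\sum_{j\le i}\pi_j\ge cT^3\pi_i$ for such $i$. By Hoeffding's inequality the other levels
have total probability at most $2e^{-2T^2}$.
\end{pro}

\noindent{\bfseries Proof of Lemma~\ref{cont} in case (B).}
Let $D\subset\Lambda_L$ be a cube of side $\ell$, with $n=m\ell^d$ sites. Let $\kappa$ be
the lowest eigenvalue of $M^D_{E+3\delta}$. If $Y^D(E-3\delta)=0$, then
$\kappa>-C_1\delta$ with a constant $C_1$, by (\ref{trunc}). Hence
\[
y(E+3\delta)-y(E-3\delta)\le\EE\,(Y^D(E+3\delta)-1)_++\PP\{-C_1\delta<\kappa\le0\}.
\]
We have $\PP\{\kappa\le0\}\le y(E+3\delta)$. In view of Lemma~\ref{pairs} it therefore
suffices to show
\begin{equation}\label{relW}
\PP\{-C_1\delta<\kappa\le0\}\le\frac CT\,\PP\{\kappa\le0\}+L^{-3d}.
\end{equation}

In case (B) the kernel of $G_{E+3\delta}$ is positive, and it is at least $c$ for
$|x-y|\le1$. By the Perron--Frobenius theorem the normalized eigenvector $v$ belonging to
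$\kappa$ is positive. Its eigenvalue equation gives
\begin{equation}\label{harnack}
v(x)\ge c\,v(y)\qquad\text{for }x,y\in D,\ |x-y|\le1 .
\end{equation}
Partition $D$ into cubes $R$ of side $T^8$ and define the events
\begin{align*}
\mathcal A_R&:=\{-C_1\delta<\kappa\le0,\ \max\nolimits_Rv\ge n^{-1/2}\},\\
\mathcal D_R&:=\{\kappa\le0,\ \dist(R,\cB)\le T\}.
\end{align*}
The $\mathcal A_R$ cover the event on the left of (\ref{relW}). Lemma~\ref{decay} shows
that $\mathcal A_R\subset\mathcal D_R$, because $C\epsilon^{-1}\log T\le T$. The event
$\mathcal D_R$ is preserved when the potential is lowered.

Let $\omega\in\mathcal A_R$. By (\ref{harnack}), $v^2\ge n^{-1}e^{-CT^8}$ on all of $R$.
Lower the potential, by at least $\omega_{\max}/3$ at some site of $R$. With $v$ as a
trial function we see that the new lowest eigenvalue is at most
$-cn^{-1}e^{-CT^8}<-C_1\delta$. So the new configuration is not in $\mathcal A_R$.

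Let $\mu_-$ and $\mu_+$ be $\mu$ conditioned on $[0,\omega_{\max}/3]$ and on
$[2\omega_{\max}/3,\omega_{\max}]$. For some $\theta>0$ we have
$\mu\ge\theta(\mu_-+\mu_+)$. So the potential in $R$ can be generated as follows. Each
site is \emph{free} with probability $2\theta$. A free site receives one value from
$\mu_-$ and one from $\mu_+$, and a fair coin chooses between them. The other sites are
sampled from the normalized remainder of $\mu$.

Except with probability $e^{-cT^8}$ there are at least $\theta T^8$ free sites. Condition
on everything but the coins. Then $\mathcal A_R$ is an antichain and $\mathcal D_R$ is
decreasing. Lemma~\ref{sperner} yields
\begin{equation}\label{AR}
\PP(\mathcal A_R)\le CT^{-3}\,\PP(\mathcal D_R)+e^{-T^2}.
\end{equation}

Suppose that more than $2^dT^2$ of the cubes $R$ are within distance $T$ of $\cB$. Then
$T^2$ of them are pairwise non-adjacent, and the bad cubes near these are disjoint. By
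(\ref{crowd}) this has probability at most $e^{-T^2}$. Therefore
\[
\sum_R\PP(\mathcal D_R)\le2^dT^2\,\PP\{\kappa\le0\}+\ell^de^{-T^2}.
\]
Summing (\ref{AR}) over $R$ proves (\ref{relW}).
\qed

\noindent{\bfseries Proof of Theorem~\ref{main}\,(ii).}
Take $L'=L$ and fix $0=t_0<t_1<\dots<t_r=t$. Put $e_i:=E_{t_i}$ for $i\ge1$ and
$e_0:=-\epsilon/2$. For $E=e_i$ consider the two chains of inequalities
\begin{align*}
\sum_jZ_j(E-\delta)&\le\sum_jY_j(E)\le X_L(E)\le Y^\Lambda(E+\delta),\\
\sum_jZ_j(E-\delta)&\le Y^U(E-\delta)\le Y^U(E+\delta)\le Y^\Lambda(E+\delta).
\end{align*}
For $i=0$ all terms vanish, by (\ref{XY}). For $i\ge1$ the expectation of the left end is
at least $(1-C/T)Ky(E-2\delta)-\delta$, by Lemma~\ref{clus} and (\ref{lower}). The
expectation of the right end is bounded in (\ref{sand}). By (\ref{limit}) both tend to
$t_i$.

So with probability tending to one all these inequalities are equalities, for all $i$. We
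work on this event. There $Z_j(e_i-\delta)=Y_j(e_i)$ for every $j$. No $Y^\cC$ changes
between $e_i-\delta$ and $e_i+\delta$. Every cluster with $Y^\cC(e_i+\delta)>0$ lies in
one of the $D_j$.

Let $\psi$ be a normalized eigenfunction of $H_{\omega,L}$ with eigenvalue
$\lambda\in\,]e_{i-1},e_i]$. Then $v:=(w-V_\omega)\psi$ satisfies $\bar M_\lambda v=0$, so
(\ref{out}) holds for $v$ by Lemma~\ref{decay}. At a maximum point $x$ of $|\psi|$ we have
$|v(x)|\ge cL^{-d/2}$. Hence $x$ lies in a cluster $\cC$.

By (\ref{trunc}) and (\ref{out}), $\|M^\cC_\lambda\one_\cC v\|\le C\delta^2$. So
$M^\cC_\lambda$ has an eigenvalue of modulus at most $CL^{d/2}\delta^2$, and therefore
$Y^\cC(\lambda+\delta)>Y^\cC(\lambda-\delta)$. It follows that $x$ lies in a cube $D_j$
with $Y_j(e_i)>Y_j(e_{i-1})$.

If $]e_{i-1},e_i]$ contains exactly one eigenvalue, there is exactly one such $j$. By part
(i), the probability that one of the intervals contains two eigenvalues is at most
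$t\max_i(t_i-t_{i-1})+o(1)$. By Proposition~\ref{tech}\,(c), with probability tending to
one, different intervals belong to different cubes. The $Y_j$ are exchangeable. So, given
the increments of $\sum_jY_j$, these cubes form a uniform sample without replacement from
$D_1,\dots,D_K$. The grid of cubes, divided by $L$, becomes equidistributed in $[0,1]^d$.
Let first $L\to\infty$, then refine the partition, and finally let $t\to\infty$. This
proves (ii).
\qed

\end{document}
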